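# On the Stability of the Higgs Vacuum in the Energy Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Yang–Mills–Higgs equations on $\mathbb R^{1+3}$ with a compact gauge group which is completely broken by the vacuum. We prove that all data of small energy scatter to free massive fields in the energy norm, provided that no mass is the sum of two masses with which it interacts. No decay, symmetry or extra regularity is assumed, and resonant masses are allowed. For the $U(1)$ and $SU(2)$ models the condition is $m_H\ne2m_W$, and we show that our space-time bound fails at $m_H=2m_W$. The proof rests on two bilinear estimates for waves of bounded quadratic variation.

## 1. Introduction

Let $G$ be a compact Lie group acting orthogonally on $\mathbb R^N$, with an invariant inner product on its Lie algebra $\mathfrak g$, and let $W$ be an invariant polynomial of degree at most four. A Yang–Mills–Higgs field on Minkowski space $\mathbb R^{1+3}$ is a pair of maps $A_\alpha:\mathbb R^{1+3}\to\mathfrak g$, $\phi:\mathbb R^{1+3}\to\mathbb R^N$ which is a critical point of
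$$\mathcal L=\int\tfrac14\langle F^{\alpha\beta},F_{\alpha\beta}\rangle+\tfrac12\langle D^\alpha\phi,D_\alpha\phi\rangle+W(\phi)\,dt\,dx .$$
Here $D_\alpha=\partial_\alpha+A_\alpha$, $F_{\alpha\beta}=[D_\alpha,D_\beta]$, and the signature is $(-,+,+,+)$. The conserved energy
$$\mathcal E=\int_{\mathbb R^3}\tfrac12\sum_{\alpha<\beta}|F_{\alpha\beta}|^2+\tfrac12\sum_\alpha|D_\alpha\phi|^2+W(\phi)\,dx$$
is gauge invariant. We assume that the symmetry is completely broken:

**(H1)** There is $\phi_*\in\mathbb R^N$ with trivial stabiliser such that $W(\phi_*)=0$ and $W(\phi)\ge c\operatorname{dist}(\phi,G\phi_*)^2$ for some $c>0$.

Let $KX=X\phi_*$ for $X\in\mathfrak g$. Define the matrix $M^2$ on $\mathfrak g^3\oplus\mathbb R^N$ to be $K^*K$ on each copy of $\mathfrak g$, and $KK^*+W''(\phi_*)$ on $\mathbb R^N$. By (H1) it is positive definite. The eigenvalues of $M$ are the *masses*. Three masses *interact* if the polarised cubic part of the static energy does not vanish on fields with values in the three eigenspaces. Our second assumption is:

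**(H2)** If the masses $m_0,m_1,m_2$ interact, then $m_0\neq m_1+m_2$.

The basic examples are $U(1)$ acting on $\mathbb C$ and $SU(2)$ acting on $\mathbb C^2$, with $W$ a positive multiple of $(|\phi|^2-1)^2$. They have one vector mass $m_W$ and one Higgs mass $m_H$. The triple $(m_W,m_H,m_H)$ does not interact if the two masses differ, so (H2) says exactly that $m_H\ne2m_W$.

Global existence of smooth solutions is due to Eardley–Moncrief [6]. The finite energy theory goes back to Klainerman–Machedon [14, 15], see also Keel [12] and Tesfahun [27]. These results do not give the asymptotic behaviour. Stability of the broken vacuum for $G=U(1)$ was proved by Tsutsumi [28], and with a Dirac field by Dong–LeFloch–Wyatt [5], for small, smooth and localised data. Localisation is also assumed in the general theory of Klein–Gordon systems [13, 22, 8, 11, 4]. Without it, Schottdorf [21] proved scattering for quadratic systems with no derivatives in the nonlinearity and with $\max m_j<2\min m_j$. Candy–Herr [2] treated the resonant Dirac–Klein–Gordon system, assuming angular regularity.

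In this paper we address the question whether small energy alone implies scattering. To our knowledge this has been open even for $G=U(1)$. There are two difficulties.

The first arises if $m_0>m_1+m_2$, for instance if a Higgs boson can decay into two vector bosons. Then quadratic resonances occur and normal forms are unavailable. The natural bound for the resonant interaction requires the bilinear (adjoint) Fourier restriction estimate in $L^{3/2}(\mathbb R^{1+3})$, which is the endpoint exponent. For free waves, the non-endpoint theory is due to Wolff [30] and Tao [25]. The endpoint was obtained by Tao [24] for the cone, see also Yang [31] for the paraboloid, and recently by Temur [26] for curved hypersurfaces. We need it in the larger space $V^2$, for which non-endpoint results were proved in [1, 2].

The second difficulty is present for all masses. Heuristically, a packet of unit size, frequency $\lambda$ and energy $\varepsilon^2$ carries charge $\varepsilon^2/\lambda$ and remains coherent for time $\lambda$. Its potential therefore has an effect of size $\varepsilon^2$ on a co-moving wave, however large $\lambda$ is. So on long time scales the individual terms of the equation are borderline at the energy regularity. An attempt to bound the potential in $L^1_tL^\infty_x$ runs into the false endpoint Strichartz estimate [20] in the two transverse variables.

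We prove small energy scattering under (H1) and (H2), see Theorem 2.1. We use the null structure of [14, 15] and an auxiliary norm modelled on the $Z$ norm of Krieger–Sterbenz–Tataru [18], with $L^1_tL^\infty_x$ replaced by a multiplier norm. Two bilinear estimates then close the iteration. One is a $U^2\times V^2$ bound in $L^2_{t,x}$ with no loss in the frequency of the $V^2$ factor. The use of such bounds is due to Candy–Herr [3], who prove one for transverse waves; ours includes parallel waves. The other is the endpoint restriction estimate in $V^2\times V^2$.

Condition (H2) cannot be dropped from the theorem. At $m_H=2m_W$, where long-lived oscillons were observed numerically [7], we show that the space-time bound fails at arbitrarily small energy. We do not decide whether every small solution eventually scatters in that case. Models with an unbroken subgroup, such as the full electroweak theory, are not covered.

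In Section 2 we state the result, introduce the function spaces and reduce the proof to one nonlinear estimate, which is proved in Section 3. Section 4 concerns the gauge, and Section 5 the threshold. The endpoint bilinear restriction estimate is proved in Section 6.

### 1.1. Notation

The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. The smooth projection $P_\lambda$ localises to $\langle\xi\rangle\sim\lambda$, and $u_\lambda=P_\lambda u$. For dyadic $\theta\le1$, the multipliers $R_\kappa$ form a smooth even partition of unity subordinate to caps $\kappa$ of radius $\theta$ in the space of lines through the origin. For $\theta=1$ there is one cap and $R_\kappa=1$. A multiplier is *admissible* if its kernel is uniformly bounded in $L^1$.

A *phase* is a function $\omega(\xi)=\pm(m^2+|\xi|^2)^{1/2}$, where $m$ is a mass. We write $L^qL^r=L^q_tL^r_x$ and fix $\sigma=1/100$. Constants may depend on the model.

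## 2. A solution to the scattering problem

### 2.1. The gauge and the main result

Put $\psi=(A_1,A_2,A_3,\phi-\phi_*)$ and $\pi=(F_{01},F_{02},F_{03},D_0\phi)$. A $\mathfrak g$-valued function $X$ acts on such fields by the skew-symmetric map $X\cdot(A_j,\varphi)=([X,A_j],X\varphi)$. Let $\psi^\sharp$ be the adjoint of $X\mapsto X\cdot\psi$, and set
$$\mathcal DX=(\nabla X,-KX),\qquad\mathcal D_\psi X=\mathcal DX-X\cdot\psi .$$
Write $\mathcal E=\frac12\|\pi\|_{L^2}^2+\mathcal W(\psi)$ and $\mathcal W=\mathcal W_2+\mathcal W_3+\mathcal W_4$, with $\mathcal W_k$ homogeneous of degree $k$. The field equations are
$$\partial_t\psi=\pi+\mathcal D_\psi A_0,\qquad\partial_t\pi+A_0\cdot\pi+\mathcal W'(\psi)=0,\qquad\mathcal D_\psi^*\pi=0 .\tag{2.1}$$
A *finite energy datum* is a pair $(\psi,\pi)\in H^1_{loc}\times L^2$ with $\mathcal E<\infty$ which satisfies the last equation, the Gauss law.

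As in Stuart [23], we require $\psi$ to be orthogonal to the gauge orbit of the background:
$$\mathcal D^*\psi=-\operatorname{div}A-K^*(\phi-\phi_*)=0 .\tag{2.2}$$
Define
$$\Lambda=(\mathcal D^*\mathcal D)^{-1}=(-\Delta+K^*K)^{-1},\qquad\mathbb P=1-\mathcal D\Lambda\mathcal D^*,\qquad H=(-\Delta+M^2)^{1/2}.$$
The projection $\mathbb P$ has a smooth symbol of order zero. Invariance of $W$ gives $W''(\phi_*)K=0$, so $\mathbb P$ commutes with $M$ and $H$. Integration by parts shows $2\mathcal W_2(\psi)+\|\mathcal D^*\psi\|_{L^2}^2=\|H\psi\|_{L^2}^2$. Hence the linearised equations are the Proca and Klein–Gordon equations
$$(\partial_t^2+H^2)\psi=0,\qquad\mathcal D^*\psi=0.\tag{2.3}$$

**Theorem 2.1.** *Assume* (H1) *and* (H2). *There is $\varepsilon_0>0$ such that every finite energy datum with $\mathcal E=\varepsilon^2\le\varepsilon_0^2$, after a gauge transformation in $H^2_{loc}$, launches a solution $(\psi,\pi,A_0)\in C(\mathbb R;H^1\times L^2\times H^{3/2})$ of* (2.1), (2.2) *with*
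$$\|\psi\|_{L^\infty H^1}+\|\pi\|_{L^\infty L^2}+\|\psi\|_{L^2L^6}\lesssim\varepsilon .\tag{2.4}$$
*There are finite energy solutions $\psi^\pm$ of* (2.3) *such that*
$$\|\psi(t)-\psi^\pm(t)\|_{H^1}+\|\pi(t)-\partial_t\psi^\pm(t)\|_{L^2}+\|A_0(t)\|_{H^{3/2}}\to0\quad\text{as }t\to\pm\infty .$$
*The solution depends analytically on $(\psi,\mathbb P\pi)(0)\in H^1\times L^2$, uniformly in time, and it is smooth if these data are in $H^\infty$. The maps from these data to the data of $\psi^\pm$ are analytic diffeomorphisms near the origin.*

Thus the solution is the unique limit of smooth solutions in this gauge. It also follows that the energy in unit balls tends to zero uniformly, so there are no breathers or travelling waves of small energy.

We now eliminate the constraints. Given small $\mathbf u=\mathbb P\mathbf u\in L^2$ with values in the complexification of $\mathfrak g^3\oplus\mathbb R^N$, set $\psi=H^{-1}\operatorname{Re}\mathbf u$ and $p=\operatorname{Im}\mathbf u$. Define $Y,\pi,A_0$ by
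$$Y=\Lambda\psi^\sharp(p+\mathcal DY),\qquad\pi=p+\mathcal DY,\qquad A_0=-Y+\Lambda\mathcal D^*(A_0\cdot\psi).\tag{2.5}$$
The reduced equation is
$$(\partial_t+iH)\mathbf u=\mathcal N(\mathbf u):=-H\mathbb P(A_0\cdot\psi)-i\mathbb P\big(\mathcal W_3'(\psi)+\mathcal W_4'(\psi)+A_0\cdot\pi\big).\tag{2.6}$$
The next two lemmas use only (H1), and are proved in Section 4.

**Lemma 2.2.** *A datum of small energy $\varepsilon^2$ is gauge equivalent to one which satisfies* (2.2) *and $\|\psi\|_{H^1}+\|\pi\|_{L^2}\lesssim\varepsilon$.*

**Lemma 2.3.** *The equations* (2.5) *are uniquely solved by Neumann series, and $\|Y\|_{H^{3/2}}+\|A_0\|_{H^{3/2}}\lesssim\|\psi\|_{L^6}\|p\|_{L^2}$. A datum as in Lemma 2.2 is recovered from $\mathbf u=H\psi+i\mathbb P\pi$. Every small solution $\mathbf u=\mathbb P\mathbf u\in C_tL^2$ of* (2.6) *yields a solution of* (2.1), (2.2).

### 2.2. The spaces $U^2$ and $V^2$

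A *step wave* with phase $\omega$ is a finite sum $\sum_J1_J(t)e^{-it\omega(D)}f_J$ over disjoint intervals $J=[a,b)$ with $-\infty<a<b\le\infty$. It is an *atom* if $\sum_J\|f_J\|_{L^2}^2=1$, and $U^2_\omega$ is the corresponding atomic space. The space $V^2_\omega$ consists of the right-continuous $w$ for which $e^{it\omega(D)}w(t)$ vanishes at $-\infty$ and has finite quadratic variation in $L^2$. We omit $\omega$ when it is clear.

Let $C_{<d}$ be the multiplier $\chi((\tau+\omega(\xi))/d)$, where $\chi\in C_c^\infty(-2,2)$ is even and equals one on $[-1,1]$. Put $C_{\ge d}=1-C_{<d}$. Further, define
$$\mathcal IF(t)=\int_{-\infty}^te^{-i(t-s)\omega(D)}F(s)\,ds,\qquad\|F\|_{N_\omega}=\sup\Big|\int F\bar w\,dt\,dx\Big|,$$
where the supremum is over $w$ with compact support in time and $\|w\|_{V^2_\omega}\le1$. We use the following facts from [17, 9] and [3, Sections 4–6].

* **(F1)** $U^2\subset V^2\subset L^\infty L^2$, and $e^{it\omega(D)}w(t)$ converges as $t\to\infty$ for $w\in V^2$.
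* **(F2)** If spatial multipliers satisfy $\sum_k|a_k(\xi)|^2\le C^2$, then $\sum_k\|a_k(D)u\|_{U^2}^2\le C^2\|u\|_{U^2}^2$.
* **(F3)** $C_{<d}$ is uniformly bounded on $U^2$ and $V^2$, and $\|C_{\ge d}w\|_{L^2L^2}\lesssim d^{-1/2}\|w\|_{V^2}$.
* **(F4)** If $\|w\|_{V^2}\le1$, then $w=\sum_{k\ge0}w_k$, where $w_k$ is a step wave with $O(4^k)$ steps, each of $L^2$ norm $O(2^{-k})$. (See the proof of [9, Proposition 2.5].)
* **(F5)** If $F\in L^1_{loc}L^2$ vanishes for $t<0$ and $\|F\|_N<\infty$, then $\mathcal IF\in U^2$ and $\|\mathcal IF\|_{U^2}\lesssim\|F\|_N$.

### 2.3. The solution space

For a bounded scalar function $a$, let $\|a\|_{\mathcal M}$ be the least constant such that
$$\|af\|_{N_\omega}+\lambda^{-1/10}\|af\|_{L^1L^2}\le\|a\|_{\mathcal M}\|f\|_{U^2_{\omega'}}\tag{2.7}$$
for all phases $\omega,\omega'$, all $\lambda$, and all $f$ with frequencies in the support of $P_\lambda$. Let $d(\lambda,\theta)=c_*\lambda\theta^2$, where the small constant $c_*$ is fixed in Lemma 3.4. Define
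$$\|u\|_X^2=\sum_\lambda\|u_\lambda\|_{U^2}^2,\qquad\|u\|_Z=\sup_\lambda\ \sup_{\lambda^{-1}\le\theta\le1}\lambda^{-3/4}\theta\Big(\sum_\kappa\|C_{\ge d(\lambda,\theta)}R_\kappa u_\lambda\|_{\mathcal M}^2\Big)^{1/2},$$
where $\kappa$ runs over the caps of radius $\theta$.

The space $S$ consists of the functions which vanish for $t<0$, are continuous in $L^2$ for $t\ge0$, and have $\|u\|_S=\|u\|_X+\|u\|_Z<\infty$. It is complete, since the $\mathcal M$ norm is lower semicontinuous under uniform convergence. For vectors, we use an eigenbasis of $M$ and give a component of mass $m$ the positive phase with that mass. Complex conjugation reverses the phase and preserves all norms.

Let $G_d=C_{\ge d}(\partial_t+i\omega(D))^{-1}$. Define $\|F\|_{Z'}$ in the same way as the $Z$ norm, with $G_d$ in place of $C_{\ge d}$, and put
$$\|F\|_{S'}=\Big(\sum_\lambda\|F_\lambda\|_N^2\Big)^{1/2}+\|F\|_{Z'} .$$

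**Theorem 2.4.** *Assume* (H1) *and* (H2). *Near the origin of $\{\mathbf u\in S:\mathbb P\mathbf u=\mathbf u\}$ we have $\mathcal N(\mathbf u)=\sum_{k\ge2}\mathcal N_k(\mathbf u,\dots,\mathbf u)$, where $\mathcal N_k$ is real multilinear and*
$$\|\mathcal N_k(\mathbf u_1,\dots,\mathbf u_k)\|_{S'}\le C^k\prod_j\|\mathbf u_j\|_S .$$

### 2.4. Small energy scattering

*Proof of Theorem 2.1.* By Lemmas 2.2 and 2.3 and time reversal, it suffices to solve
$$\mathbf u=1_{t\ge0}e^{-itH}f+\mathcal I\mathcal N(\mathbf u)$$
for $f=\mathbb Pf$ with $\|f\|_{L^2}\lesssim\varepsilon$. By Theorem 2.4, Lemma 3.1(iv) below and the analytic implicit function theorem, there is a unique small solution in $S$. It depends analytically on $f$, and $\|\mathbf u\|_S\lesssim\varepsilon$.

The Strichartz estimate $\|e^{-it\omega(D)}f\|_{L^2L^6}\lesssim\|f\|_{H^{5/6}}$ from [19] extends to atoms. It gives
$$\|\psi\|_{L^2L^6}\lesssim\sum_\lambda\lambda^{-1/6}\|\mathbf u_\lambda\|_{U^2}\lesssim\|\mathbf u\|_X,\tag{2.8}$$
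and (2.4) follows.

By (F1) and the square summability in $X$, $e^{itH}\mathbf u(t)$ converges in $L^2$ to some $f_+$. Put $\psi^+=H^{-1}\operatorname{Re}e^{-itH}f_+$. Finite energy free solutions tend to zero in $L^6$, by density and dispersion. So $Y$ and $A_0$ tend to zero in $H^{3/2}$ by Lemma 2.3, which proves scattering. The map $f\mapsto f_+$ is analytic, and its derivative at zero is the identity.

Finally, the solution map commutes with spatial translations. If $f\in H^\infty$, then $y\mapsto f(\cdot+y)$ is smooth with values in $L^2$. Hence the solution is smooth in $x$, and by the equations also in $t$. ∎

## 3. Multilinear estimates

### 3.1. Properties of the iteration space

**Lemma 3.1.**

1. *We have $\|a\|_{\mathcal M}\lesssim\|a\|_{L^1L^\infty}$, and convolution with $L^1(\mathbb R^{1+3})$ is bounded on $\mathcal M$.*
2. *If $\lambda^{-1}\le\theta\le1$, $\kappa$ has radius $\theta$ and $d>0$, the kernel of $G_{d(\lambda,\theta)}C_{\ge d}P_\lambda R_\kappa$ has $L^1$ norm $\lesssim\max(d,\lambda\theta^2)^{-1}$. If $C_{\ge d}$ is omitted, the bound is $(\lambda\theta^2)^{-1}$.*
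3. *We have $\|F_\lambda\|_{Z'}\lesssim\lambda^{-1/4}\|F\|_{L^1L^2}$ and $\|F\|_{S'}\lesssim\|F\|_{L^1L^2}$.*
4. *If $F\in L^\infty H^{-2}$ vanishes for $t<0$, then $\|1_{t\ge0}e^{-it\omega(D)}f+\mathcal IF\|_S\lesssim\|f\|_{L^2}+\|F\|_{S'}$.*

We refer to these parts as (i)–(iv).

*Proof.* Part (i) follows from Hölder's inequality and the translation invariance of (2.7).

The operator in (ii) has the form
$$F\mapsto\int k(s)\,e^{-is\omega(D)}P_\lambda R_\kappa F(t-s)\,ds,$$
where $|k(s)|\lesssim_n\langle d's\rangle^{-n}$ for all $n$ and $d'=\max(d,\lambda\theta^2)$. On each half of the sector, after subtracting a linear function, $\omega$ is a symbol of size $\lambda\theta^2+\lambda^{-1}\lesssim\lambda\theta^2$ adapted to a box of dimensions $\lambda\times\lambda\theta\times\lambda\theta$. So the kernel of $e^{-is\omega(D)}P_\lambda R_\kappa$ has $L^1$ norm $\lesssim\langle\lambda\theta^2s\rangle^C$, and (ii) follows.

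By Bernstein's inequality,
$$\|G_{d(\lambda,\theta)}R_\kappa F_\lambda\|_{L^1L^\infty}\lesssim(\lambda\theta^2)^{-1}\lambda^{3/2}\theta\,\|R_\kappa F_\lambda\|_{L^1L^2}.$$
Square summation with Minkowski's inequality gives (iii). The same computation applies to $F=\delta_0(t)f$. Together with (F5) and $C_{\ge d}\mathcal IF=G_dF$, this gives (iv). ∎

### 3.2. Bilinear $L^2_{t,x}$ estimates

Part (i) of the next lemma is an improved Strichartz estimate in the spirit of Klainerman–Tataru [16]. The point of (ii) and (iii) is that the factor $\lambda^\sigma$ is absent.

**Lemma 3.2.** *Let $1\le\nu\lesssim\lambda$. Suppose that each of $u,v$ has frequencies in a cube of side $O(\nu)$ intersected with $\{\langle\xi\rangle\sim\lambda\}$. Then, for all phases and all $w\in V^2$,*

* (i) $\|u\|_{L^2L^\infty}\lesssim(\nu\lambda)^{1/2}\lambda^\sigma\|u\|_{U^2}$,
* (ii) $\|uw\|_{L^2L^2}\lesssim(\nu\lambda)^{1/2}\|u\|_{U^2}\|w\|_{V^2}$,
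* (iii) $\|uv\|_{\mathcal M}\lesssim\nu\lambda\|u\|_{U^2}\|v\|_{U^2}$.

*Proof.* For (i) and (ii) we may take $u$ to be a free wave, by the atomic structure, and all phases to be positive, by conjugation. After a finite subdivision and a permutation of coordinates,
$$u=Ef:=e^{-it\omega(D)}\beta(D)f,\qquad\beta(\xi)=\beta_1(\xi_1)\beta_2(\xi'/\lambda).$$
Here $\beta_1,\beta_2$ are bump functions, and $\beta_1$ is supported in an interval of length $O(\nu)$ on which $\langle\xi_1\rangle\sim\lambda$. For fixed $\xi_1$, the Hessian of $\omega$ in $\xi'$ is comparable to $\lambda^{-1}$. Stationary phase in two and in three variables bounds the kernel $\mathcal K$ of $EE^*$ by
$$|\mathcal K(t,x)|\lesssim\min\big(\lambda^3,\ \nu\lambda|t|^{-1},\ \lambda^C|t|^{-3/2}\big).\tag{3.1}$$
Thus $\|\mathcal K\|_{L^1L^\infty}\lesssim\nu\lambda\log(2\lambda)$, which proves (i).

For (ii), first let $w$ be a free wave with phase $\omega'$. For fixed $\xi$ and $\eta_1$, the function $\Phi(\eta')=\omega(\eta)+\omega'(\xi-\eta)$ has Hessian $\gtrsim\lambda^{-1}$ on a disc containing the slice of $\operatorname{supp}\beta$. In polar coordinates about its minimum point on the disc, $\partial_r\Phi\gtrsim r/\lambda$. Hence $\{|\Phi-\tau|\le h\}$ has area $O(\lambda h)$. Integrating in $\eta_1$, the Cauchy–Schwarz and Plancherel argument gives (ii) in this case.

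Now let $w$ be a step wave with $n$ steps of norm at most one, and put $Tf=wEf$. Choose a time $t_0$ which divides the steps into two groups of at most $\lceil n/2\rceil$, and write $T=T_-+T_+$ accordingly. Regarding $TT^*$ as a block matrix,
$$\|T\|^2\le\max_\pm\|T_\pm\|^2+\|T_+T_-^*\| .$$
By (3.1), $\|wF(t)\|_{L^1}\le\|F(t)\|_{L^2}$, and Hilbert's inequality,
$$|\langle T_+T_-^*F,F'\rangle|\lesssim\nu\lambda\iint_{s<t_0<t}\frac{\|F(s)\|_{L^2}\|F'(t)\|_{L^2}}{t-s}\,ds\,dt\lesssim\nu\lambda\|F\|_{L^2L^2}\|F'\|_{L^2L^2}.$$
Induction gives $\|T\|^2\lesssim\nu\lambda\log(2n)$. Now (F4) proves (ii).

For (iii), normalise $u,v$, and let $f$ have frequency $\lambda'$ and $U^2$ norm one. Since $|\int uvf\bar w|\le\|uw\|_{L^2L^2}\|vf\|_{L^2L^2}$, part (ii) gives $\|uvf\|_N\lesssim\nu\lambda$. By (ii), and by (i) applied to $f$,
$$\|vf\|_{L^2L^2}\lesssim\min\big((\nu\lambda)^{1/2},(\lambda')^{1+\sigma}\big)\lesssim(\nu\lambda)^{1/2}\lambda^{-\sigma}(\lambda')^{1/10}.$$
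Multiplying by the bound (i) for $u$ gives $\|uvf\|_{L^1L^2}\lesssim\nu\lambda(\lambda')^{1/10}$. ∎

### 3.3. Null structure and resonances

Throughout, $\xi_1,\xi_2$ are the input frequencies of a bilinear multiplier and $\xi_0=\xi_1+\xi_2$.

**Lemma 3.3.** *Each component of $\mathbb P\mathcal W_3'(\psi)$ is a finite sum of terms $\mathcal Q(u,v)$. Here $u,v$ are components of $\mathbf u$ or $\bar{\mathbf u}$, the masses of $u$, $v$ and the output interact, and $\mathcal Q$ has symbol*
$$\frac{a_0(\xi_0)a_1(\xi_1)a_2(\xi_2)\,n}{\langle\xi_1\rangle\langle\xi_2\rangle},\qquad n\in\Big\{1,\ \frac{\xi_l^k}{\langle\xi_i\rangle},\ \frac{(\xi_1\wedge\xi_2)^k}{\langle\xi_i\rangle}\Big\}.$$
*The $a_j$ are symbols of order zero, $i,l\in\{0,1,2\}$, and $k$ indexes components.*

*Proof.* Up to terms without derivatives, $\mathcal W_3(\psi)=\int\sum_j\langle\partial_j\psi,A_j\cdot\psi\rangle\,dx$. Pair $\mathbb P\mathcal W_3'(\psi)$ with a test field, and split all three fields into eigenspaces of $M$. We obtain the polarisation of $\mathcal W_3$ at three fields satisfying (2.2).

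Each derivative term has the form $\int\sum_jB_j(\partial_jf)g$. Here $B$ is a component of the vector part of one of the fields, and $\operatorname{div}B=h$ is a linear combination of components of the same field. We have
$$B_j=b_j+\sum_k\partial_kb_{jk},\qquad b_j=\frac{B_j-\partial_jh}{1-\Delta},\qquad b_{jk}=\frac{\partial_jB_k-\partial_kB_j}{1-\Delta}.$$
Both $b_j$ and $b_{jk}$ are multipliers of order $-1$ applied to that field. The term $b_j$ gives the second type of $n$. By antisymmetry, $b_{jk}$ gives the third. ∎

We decompose $\mathcal Q$ into pieces with $\langle\xi_j\rangle\sim\lambda_j$. By symmetry assume $\lambda_1\le\lambda_2$. There are two cases.

* **(LH)** $\lambda_2\le8\lambda_0$. Put $\mu=\lambda_1$, $\xi_L=\xi_1$ and $\lambda=\lambda_0\sim\lambda_2$.
* **(HH)** $\lambda_2>8\lambda_0$. Put $\mu=\lambda_0$, $\xi_L=\xi_0$ and $\lambda=\lambda_2\sim\lambda_1$.

Next we make a smooth Whitney decomposition in the angle between the lines through $\xi_L$ and $\xi_2$, stopping at scale $1/\mu$. A piece at scale $\theta\in[1/\mu,1]$ confines both lines to caps of radius $O(\theta)$ near one cap $\kappa$. The angle is $\sim\theta$, unless $\theta\sim1/\mu$. If $\mu\lesssim1$, we take $\theta=1$ and use no angular cutoffs.

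The third line is automatically within $O(\theta)$ of $\kappa$, and we insert a cutoff expressing this. Splitting $\xi_L$ and $\xi_2$ into components parallel and orthogonal to the axis of $\kappa$ shows that $n/(\lambda\theta)$ is a finite sum of products of admissible multipliers. Here we also use $\lambda/\mu\le\lambda\theta$. Hence $\mathcal Q(u,v)$ is a sum of *elementary terms*
$$\gamma\,L_0(L_1u\cdot L_2v),\qquad\gamma=\begin{cases}\theta/\mu&\text{in case (LH),}\\ \theta/\lambda&\text{in case (HH),}\end{cases}\tag{3.2}$$
with $O(1)$ terms for each $(\lambda_0,\lambda_1,\lambda_2,\theta,\kappa)$. Each $L_j$ is an admissible multiplier times $P_{\lambda_j}$, supported within angle $O(\theta)$ of $\kappa$.

Let $\omega_1,\omega_2,\omega_0$ be the phases of $u$, $v$ and the output, and put
$$\Omega=\omega_1(\xi_1)+\omega_2(\xi_2)-\omega_0(\xi_0).$$

**Lemma 3.4.** *If $c_*$ is small enough, then after a further subdivision into $O(1)$ pieces, each elementary term is of one of two types.*

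* *Non-resonant: $|\Omega|\ge10\,d(\mu,\theta)$ on its support.*
* *Resonant: $\mu\sim\lambda$, $\theta\sim1/\lambda$, and*
$$\int|L_1u\,L_2v\,L_0^*w|\,dt\,dx\lesssim\lambda^{3/2}\|L_1u\|_{V^2}\|L_2v\|_{V^2}\|w\|_{V^2_{\omega_0}}.\tag{3.3}$$

*Proof.* Let $s_j$ be the sign and $m_j$ the mass of $\omega_j$. Put $\zeta_j=s_j\xi_j/m_j$ and
$$g_{ij}=\langle\zeta_i\rangle\langle\zeta_j\rangle-\zeta_i\cdot\zeta_j .$$
This is the hyperbolic cosine of the distance from $\zeta_i$ to $\zeta_j$ in the metric $\langle\zeta\rangle^{-2}(|d\zeta|^2+|\zeta\wedge d\zeta|^2)$.

The vectors $p_j=(\omega_j(\xi_j),\xi_j)$ satisfy $p_1+p_2-p_0=(\Omega,0)$. Taking Minkowski squares and using $|\Omega|\lesssim\lambda$, we obtain, for $\{i,j,k\}=\{0,1,2\}$ and a suitable sign,
$$\lambda|\Omega|\gtrsim|m_i^2+m_j^2-m_k^2\pm2m_im_jg_{ij}| .$$
By (H2) the right side is nonzero at $g_{ij}=1$. So there are $c_0,C_0>0$ such that
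$$\lambda|\Omega|\gtrsim g_{ij}\quad\text{whenever }g_{ij}\notin[1+c_0,C_0].\tag{3.4}$$
Moreover,
$$g_{L2}\ge\frac{1+|\zeta_L|^2+|\zeta_2|^2+|\zeta_L\wedge\zeta_2|^2}{2\langle\zeta_L\rangle\langle\zeta_2\rangle}\gtrsim\lambda\mu\theta^2 .$$
Thus the term is non-resonant if $\lambda\mu\theta^2$ is large.

Otherwise $\mu\sim\lambda$ and $\theta\sim1/\lambda$. Let $e$ be the axis of $\kappa$, and use the coordinates $\eta=(\zeta\cdot e/\lambda,\zeta^\perp)$. In the region $\langle\zeta\rangle\sim\lambda$, $|\zeta^\perp|\lesssim1$, which contains all three $\zeta_j$, the hyperbolic metric is comparable to $|d\eta|^2$. Subdivide each $L_j$ into $O(1)$ pieces of small diameter in $\eta$. For a triple of pieces, either some $g_{ij}$ avoids $[1+c_0,C_0]$ throughout, or all three lie in $[1+c_0/2,2C_0]$ throughout. In the first case the term is non-resonant by (3.4).

In the second case the three pieces are separated in $\eta$. For large $\lambda$ the numbers $\zeta_j\cdot e$ have the same sign, which we take to be positive. So the pieces lie in a bounded convex set on which
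$$\Phi(\eta):=\lambda(\langle\zeta\rangle-\zeta\cdot e)=\frac{1+|\eta^\perp|^2}{\eta_1+(\eta_1^2+\lambda^{-2}(1+|\eta^\perp|^2))^{1/2}}$$
has uniformly bounded derivatives. The Hessian of $\Phi$ is $\lambda/\langle\zeta\rangle$ times the hyperbolic metric. Hence $\Phi$ is uniformly convex, and $\nabla\Phi$ takes separated values on the three pieces.

Conjugate each function with negative phase, and change variables to
$$s=t/\lambda,\qquad y=(\lambda(x\cdot e-t),x^\perp).$$
This preserves $dt\,dx$, multiplies each $V^2$ norm by $\lambda^{1/2}$, and turns the phases into $m_j\Phi(\cdot/m_j)$. Now (3.3) follows from Theorem 6.1 and
$$\|f_0f_1f_2\|_{L^1}\le\prod_{i<j}\|f_if_j\|_{L^{3/2}}^{1/2}.\qquad∎$$

### 3.4. Proof of Theorem 2.4

We first prove
$$\|\mathcal Q(u,v)\|_{S'}\lesssim\|u\|_S\|v\|_S .\tag{3.5}$$
Fix $\lambda_0,\lambda_1,\lambda_2,\theta$. Write $u_\kappa=L_1u$, $v_\kappa=L_2v$ and $d=d(\mu,\theta)$. Put
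$$a=\|u_{\lambda_1}\|_{U^2},\qquad b=\|v_{\lambda_2}\|_{U^2}.$$
By (F2), $\sum_\kappa\|u_\kappa\|_{U^2}\|v_\kappa\|_{U^2}\lesssim ab$.

*Resonant terms.* Here $\gamma\sim\lambda^{-2}$, so by (3.3) their sum over $\kappa$ has $N$ norm $\lesssim\lambda^{-1/2}ab$. By Lemma 3.2(iii), each term has $\mathcal M$ norm $\lesssim\|u_\kappa\|_{U^2}\|v_\kappa\|_{U^2}$. Its support meets $O(1)$ caps of any radius $\theta'\gtrsim1/\lambda$. By Lemma 3.1(ii), the $Z'$ norm of the sum is
$$\lesssim\sup_{\theta'}\lambda^{-3/4}\theta'(\lambda\theta'^2)^{-1}ab\lesssim\lambda^{-3/4}ab .$$
Both bounds are summable.

For a non-resonant term, $C_{<d}L_0(C_{<d}u_\kappa\,C_{<d}v_\kappa)=0$. So the sum of these terms over $\kappa$ is $F_1+F_2+F_3$, where
$$F_1=\gamma\sum_\kappa L_0(C_{\ge d}u_\kappa\,v_\kappa),\qquad F_2=\gamma\sum_\kappa L_0(C_{<d}u_\kappa\,C_{\ge d}v_\kappa),$$
$$F_3=\gamma\sum_\kappa C_{\ge d}L_0(C_{<d}u_\kappa\,C_{<d}v_\kappa).$$

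*Case* (LH). The support of $L_1$ meets $O(1)$ caps of radius $\theta$. By (2.7) and the definition of $Z$,
$$\|F_1\|_N+\lambda^{-1/10}\|F_1\|_{L^1L^2}\lesssim\frac\theta\mu\sum_\kappa\|C_{\ge d}u_\kappa\|_{\mathcal M}\|v_\kappa\|_{U^2}\lesssim\mu^{-1/4}\|u\|_Z\,b .$$
For $F_2$ and $F_3$ we place $C_{<d}u_\kappa$ in $L^2L^\infty$ by Lemma 3.2(i). We apply (F3) to $v_\kappa$ in $F_2$, and to the test function in $F_3$. This gives
$$\|F_2\|_{L^1L^2}+\|F_3\|_N\lesssim\frac\theta\mu\,\mu^{1+\sigma}d^{-1/2}ab\lesssim\mu^{-1/2+\sigma}ab .$$
By Lemma 3.1(iii), $\|F_1+F_2\|_{Z'}\lesssim\lambda^{-3/20}\|u\|_S\,b$.

It remains to bound $\|F_3\|_{Z'}$. Consider output caps $\kappa'$ of radius $\theta'$, and put $\theta''=\max(\theta',\mu\theta/\lambda)$. Since $|\xi_0\wedge\xi_2|\lesssim\lambda\mu\theta$, only the part of $v_\kappa$ within angle $O(\theta'')$ of $\kappa'$ contributes to the output in $\kappa'$. These neighbourhoods overlap $O((\theta''/\theta')^2)$ times. Place both inputs in $L^2L^\infty$, and use Lemma 3.1(i), (ii) and (F2). The expression in the $Z'$ norm is then
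$$\lesssim\lambda^{-3/4}\theta'\cdot\frac{\theta}{\mu}\cdot\frac{(\mu\lambda)^{1+\sigma}\,\theta''/\theta'}{\max(\mu\theta^2,\lambda\theta'^2)}\,ab\ \lesssim\ \lambda^{1/4+2\sigma}\big((\mu\lambda)^{-1/2}+\lambda^{-1}\big)ab\ \lesssim\ \lambda^{-1/5}ab .$$

For each $\mu$ there are $O(\log2\mu)$ values of $\theta$. After summation over $\theta$ and $\mu\lesssim\lambda$, the $N$ norm is $\lesssim\|u\|_S\sum_{\lambda_2\sim\lambda}\|v_{\lambda_2}\|_{U^2}$. This is square summable in $\lambda$. The $Z'$ bounds are summable as well.

*Case* (HH). We also decompose both inputs into cubes of side $\mu$. Each cube interacts with $O(1)$ others, so (F2) still gives the factor $ab$. In each term, place an input to which $C_{\ge d}$ is not applied in $L^2L^\infty$. By Lemma 3.2(i) and (F3),
$$\|F_1\|_{L^1L^2}+\|F_2\|_{L^1L^2}+\|F_3\|_N\lesssim\frac\theta\lambda(\mu\lambda)^{1/2}\lambda^\sigma d^{-1/2}ab\lesssim\lambda^{-1/2+\sigma}ab .$$
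For $\|F_3\|_{Z'}$, we bound each product in $\mathcal M$ by Lemma 3.2(iii). The support of $L_0$ meets $O(1+\theta^2/\theta'^2)$ caps of radius $\theta'$. By Lemma 3.1(ii), the expression in the $Z'$ norm is
$$\lesssim\mu^{-3/4}\theta'\Big(1+\frac\theta{\theta'}\Big)\frac{1}{\mu\max(\theta,\theta')^2}\cdot\frac\theta\lambda\cdot\mu\lambda\,ab\lesssim\mu^{-3/4}ab .$$
We have $\sum_{\lambda_1\sim\lambda_2}ab\lesssim\|u\|_X\|v\|_X$, and every bound contains a negative power of $\mu$. This completes the proof of (3.5).

*The remaining terms.* All the following bounds are multilinear, and apply term by term to the Neumann series for (2.5). For brevity we write them for a single $\mathbf u$, with $\rho=\|\mathbf u\|_X$ small. We claim that
$$\|P_\nu(\psi^\sharp p)\|_{L^2L^2}\lesssim\nu^\sigma\rho^2,\qquad\|P_\nu\Lambda(\psi^\sharp p)\|_{\mathcal M}\lesssim\nu^{-1/2}\rho^2 .\tag{3.6}$$
Suppose first that both inputs have frequency $\lesssim\nu$. Lemma 3.2(i) gives
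$$\|\psi_{\lesssim\nu}\|_{L^2L^\infty}\lesssim\nu^\sigma\rho,\qquad\|p_{\lesssim\nu}\|_{L^2L^\infty}\lesssim\nu^{1+\sigma}\rho .$$
This suffices, since $p\in L^\infty L^2$ and $\Lambda$ has order $-2$. Otherwise both inputs have frequency $\sim\lambda\gg\nu$, and we decompose them into cubes of side $\nu$. Lemma 3.2(i) and (iii) give the constants $\lambda^{-1}(\nu\lambda)^{1/2}\lambda^\sigma$ and $\nu^{-2}\lambda^{-1}\nu\lambda$, respectively. Summation in $\lambda$ by Cauchy–Schwarz proves (3.6).

The first bound in (3.6) places $\Lambda\psi^\sharp p$ in $L^2H^{7/4}$. Since $H^1\cdot H^{3/4}\subset L^2$ and $H^1\cdot H^{7/4}\subset H^1$, the series converge in this space, and
$$\|Y\|_{L^2H^{7/4}}+\|A_0\|_{L^2H^{7/4}}\lesssim\rho^2 .$$
In particular, $A_0\in L^2L^\infty$ and $A_0,\nabla A_0,\mathcal DY\in L^2(L^2\cap L^3)$. By (2.8), the terms
$$A_0\cdot\psi,\qquad(\nabla A_0)\cdot\psi,\qquad A_0\cdot\mathcal DY,\qquad\mathcal W_4'(\psi)$$
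are $O(\rho^3)$ in $L^1L^2$, hence in $S'$.

The operator $H\mathbb P$ is a sum of multipliers of order zero composed with at most one derivative. Such multipliers are bounded on $X$ and $S'$. So only $A_0\cdot p$ and $A_0\cdot\nabla\psi$ remain, and it suffices to prove $\|A_0f\|_{S'}\lesssim\rho^2\|f\|_X$ componentwise.

By (2.5),
$$A_0+\Lambda\psi^\sharp p=-\Lambda\psi^\sharp\mathcal DY+\Lambda\mathcal D^*(A_0\cdot\psi).$$
We have $\psi^\sharp\mathcal DY\in L^1L^2$ and $A_0\cdot\psi\in L^1L^6$. The kernels of $\Lambda$ and $\Lambda\mathcal D^*$ lie in $L^2$ and $L^{6/5}$, respectively. So the right side is $O(\rho^3)$ in $L^1L^\infty$, and its product with $f$ lies in $L^1L^2$.

Finally, if $h$ has frequency $\nu$, then
$$\|hf\|_{S'}\lesssim\nu^{1/10}\|h\|_{\mathcal M}\|f\|_X .$$
Indeed, for $\lambda\gg\nu$ the product $hf_\lambda$ has frequency $\sim\lambda$, and we use (2.7) and Lemma 3.1(iii). For $\lambda\lesssim\nu$ we sum the $L^1L^2$ bounds in (2.7). By the second bound in (3.6), we can apply this with $h=P_\nu\Lambda\psi^\sharp p$ and sum over $\nu$. ∎

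## 4. The gauge condition and the constraints

*Proof of Lemma 2.2.* Let $B_j$ be the ball of radius $2$ centred at $j\in\mathbb Z^3$, and let $e_j^2$ be the energy in $B_j$. Then $\sum_je_j^2\lesssim\varepsilon^2$.

Uhlenbeck's theorem [29, Theorem 1.3] states that an $H^1$ connection on a ball with small curvature in $L^2$ has an $H^2$ gauge in which $\|A\|_{H^1}\lesssim\|F\|_{L^2}$. This gives $g_j\in H^2(B_j;G)$ for which the transformed pair $(A^j,\phi^j)$ satisfies $\|A^j\|_{H^1(B_j)}\lesssim e_j$.

By (H1), $\|\phi^j\|_{L^2(B_j)}\lesssim1$. Hence
$$\|\nabla\phi^j\|_{L^2}\lesssim e_j+\|A^j\|_{L^4}\|\phi^j\|_{L^4}\lesssim e_j(1+\|\nabla\phi^j\|_{L^2}),$$
and so $\|\nabla\phi^j\|_{L^2}\lesssim e_j$. By Poincaré's inequality and (H1), the mean of $\phi^j$ is within $O(e_j)$ of $G\phi_*$. After a constant rotation, $\|\phi^j-\phi_*\|_{H^1(B_j)}\lesssim e_j$.

On $B_j\cap B_k$, the function $h_{jk}=g_jg_k^{-1}$ satisfies
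$$\nabla h_{jk}=h_{jk}A^k-A^jh_{jk},\qquad\phi^j=h_{jk}\phi^k .$$
Since the stabiliser is trivial, $|h-1|\lesssim|h\phi_*-\phi_*|$ on $G$. Therefore $\|h_{jk}-1\|_{H^2}\lesssim e_j+e_k$.

Let $\chi_j\in C_c^\infty(B_j)$ be a periodic partition of unity. Let $\varpi$ be the nearest point projection onto $G\subset\mathbb R^{N\times N}$, and set $g=\varpi(\sum_j\chi_jg_j)$. The projection commutes with right multiplication by $G$. So on $B_k$,
$$gg_k^{-1}=\varpi\Big(1+\sum_j\chi_j(h_{jk}-1)\Big).$$
Thus $g$ is well defined. In the gauge $g$ we have $\|\psi\|_{H^1(B_k)}\lesssim\sum_{|j-k|<4}e_j$, and hence $\|\psi\|_{H^1}\lesssim\varepsilon$.

Finally, let $\psi^X$ be the transform of $\psi$ by $e^{-X}$. The map $(X,\psi)\mapsto\mathcal D^*\psi^X$ is smooth from $H^2\times H^1$ to $L^2$. Its derivative in $X$ at the origin is the isomorphism $\mathcal D^*\mathcal D$. The implicit function theorem gives $X$ with $\|X\|_{H^2}\lesssim\varepsilon$ for which (2.2) holds. The Gauss law and $\|\pi\|_{L^2}$ are gauge invariant. ∎

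*Proof of Lemma 2.3.* Solvability and the bound follow from $L^6\cdot L^2\subset H^{-1/2}$ and $H^1\cdot H^{3/2}\subset H^{1/2}$. For $\pi=p+\mathcal DY$, the first equation in (2.5) is equivalent to the Gauss law $\mathcal D^*\pi=\psi^\sharp\pi$. This proves the assertion about data.

The last equation in (2.5) says that $\mathcal D^*(\pi+\mathcal D_\psi A_0)=0$. Together with the real part of (2.6), it gives the first equation in (2.1). In particular, $\psi\in C^1L^2$.

The imaginary part of (2.6) gives $p\in C^1H^{-1}$. Take difference quotients in $\pi=p+\mathcal D\Lambda\psi^\sharp\pi$. Since $H^1\cdot H^{-1}$ and $L^2\cdot L^2$ embed in $H^{-2}$, we obtain $\pi\in C^1H^{-1}$. Thus
$$\mathcal R=\partial_t\pi+A_0\cdot\pi+\mathcal W'(\psi)$$
lies in $H^{-1}$, and $\mathbb P\mathcal R=0$. We must show that $\mathcal R=0$.

For fixed $X\in H^2$, differentiate $\langle\pi,\mathcal D_\psi X\rangle=0$ in time. Use $\langle\pi,X\cdot\pi\rangle=0$, the identity
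$$A_0\cdot\mathcal D_\psi X-X\cdot\mathcal D_\psi A_0=\mathcal D_\psi[A_0,X],$$
and the Gauss law tested against $[A_0,X]\in H^1$. This gives $\langle\partial_t\pi+A_0\cdot\pi,\mathcal D_\psi X\rangle=0$. Gauge invariance gives $\langle\mathcal W'(\psi),\mathcal D_\psi X\rangle=0$. Hence $\langle\mathcal R,\mathcal D_\psi X\rangle=0$.

Now write $\mathcal R=\mathcal Dr$ with $r=\Lambda\mathcal D^*\mathcal R\in L^2$, and choose $X=\Lambda r$. Then
$$\|r\|_{L^2}^2=\langle\mathcal Dr,X\cdot\psi\rangle\lesssim\|\psi\|_{H^1}\|r\|_{L^2}^2 .$$
Since $\psi$ is small, $r=0$. ∎

## 5. The threshold $m_H=2m_W$

**Proposition 5.1.** *Let $G=U(1)$ and $W=\frac12(|\phi|^2-1)^2$, so that $m_W=1$ and $m_H=2$. For every $T\ge1$ and all sufficiently small $\delta>0$, there is a solution of* (2.1) *on $[0,T\delta^{-2}]$ with*
$$\mathcal E\lesssim\delta,\qquad\big\||\phi|-1\big\|_{L^2([0,T\delta^{-2}];L^6)}\gtrsim(T\delta)^{1/2}.$$
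*The implicit constants do not depend on $T$.*

Hence (2.4) fails in every gauge. The $SU(2)$ model contains the $U(1)$ model as the invariant subsystem in which $A$ is diagonal and $\phi=(\phi_1,0)$. So in both models, after scaling, the conclusion of Theorem 2.1 holds if and only if $m_H\neq2m_W$.

*Proof.* Put $\mathbf u(t,x)=\delta^2e^{-itM}\mathbf z(\delta^2t,\delta x)$ and $s=\delta^2t$. Then (2.6) becomes
$$\big(\partial_s+i\delta^{-2}(H(\delta D)-M)\big)\mathbf z=e^{isM/\delta^2}\mathcal N^\delta(e^{-isM/\delta^2}\mathbf z).\tag{5.1}$$
By (2.5) and (2.6), $\mathcal N^\delta$ is built from products and from multipliers $a(\delta D)$ with $a$ of order at most zero. Its terms of degree $k$ carry a factor $\delta^{2k-4}$. So $\mathcal N^\delta$ is uniformly Lipschitz on bounded subsets of the algebra $H^2$. It converges, uniformly on compact sets, to the quadratic map obtained by setting $D=0$. The linear groups in (5.1) converge strongly to $e^{is\Delta/2M}$.

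Write $\phi=1+h+i\chi$. The projection $\mathbb P(0)$ removes $\chi$, and the terms of $\mathcal W_3$ without derivatives are $|A|^2h+2h(h^2+\chi^2)$. Let $a$ and $b$ be the components of $\mathbf z$ corresponding to $A_1$ and $h$, and set the others to zero. The non-oscillating part of the limiting equation is
$$i\partial_sa+\tfrac12\Delta a=\tfrac14b\bar a,\qquad i\partial_sb+\tfrac14\Delta b=\tfrac14a^2 .$$
This system has a standing wave $\mathbf z^0=(e^{is}a_0,e^{2is}b_0)$ with real nonzero $a_0,b_0\in H^2$, see [10].

By the Riemann–Lebesgue lemma, $\mathbf z^0$ solves the integral form of (5.1) up to an error $o(1)$ in $C([0,T];H^2)$. By Gronwall's inequality, the solution with datum $\mathbb P(\delta D)\mathbf z^0(0)$ exists on $[0,T]$ and converges to $\mathbf z^0$ in that space.

Undoing the scaling, $\|\mathbf u\|_{L^\infty L^2}\lesssim\delta^{1/2}$. So Lemma 2.3 applies, and $\mathcal E\lesssim\delta$. Moreover,
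$$|\phi|-1=\tfrac12\delta^2\cos(2t-2\delta^2t)\,b_0(\delta x)$$
up to an error $o(\delta^{3/2})$ in $L^\infty L^6$. This gives the lower bound. ∎

## 6. The endpoint bilinear restriction estimate in adapted function spaces

**Theorem 6.1.** *Let $B_1,B_2\subset\mathbb R^3$ be balls of radius at most one. Let $\Phi_j$ be real and smooth on a fixed neighbourhood of $B_j$, with bounded derivatives and $\nabla^2\Phi_j\ge c>0$. Suppose that $|\nabla\Phi_1(\xi)-\nabla\Phi_2(\eta)|\ge c$ on $B_1\times B_2$. If $u_j$ has frequencies in $B_j$, then*
$$\|u_1u_2\|_{L^{3/2}(\mathbb R^{1+3})}\lesssim\|u_1\|_{V^2_{\Phi_1}}\|u_2\|_{V^2_{\Phi_2}} .$$
*The constant depends only on $c$, the size of the neighbourhood, and finitely many derivative bounds.*

After subdividing, we may assume that the balls have a small fixed radius $\delta$. Let $E_j=e^{-it\Phi_j(D)}\beta_j(D)$, where $\beta_j\in C_c^\infty(2B_j)$ equals one on $B_j$ and $0\le\beta_j\le1$. For a function $a$ on $\mathbb R^{1+3}$, put
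$$T_a=E_1^*\,a\,E_2 .$$
Then $\|T_a\|\le\|a\|_{L^1L^\infty}$.

### 6.1. Weights which are separated in time

The next lemma is an operator form of the argument of Wolff [30] and Tao [24, 25], based on the energy flux through a cone of resonant directions. See [1] for general phases.

**Lemma 6.2.** *Suppose that $|t-t'|\sim\rho$ whenever $(t,x)\in\operatorname{supp}a$ and $(t',x')\in\operatorname{supp}a'$. Then*
$$\|T_a^*T_{a'}\|+\|T_aT_{a'}^*\|\lesssim\rho^{-1}\|a\|_{L^2}\|a'\|_{L^2}.$$

*Proof.* For $\rho\lesssim1$ this follows from Bernstein's inequality. So let $R=\rho^{1/2}$ be large, and translate so that both supports lie in $|t|\lesssim\rho$. By symmetry, it suffices to bound
$$J=\langle E_1^*(av),E_1^*(a'v')\rangle,$$
where $v=E_2g$ and $v'=E_2g'$ with $\|g\|_{L^2}=\|g'\|_{L^2}=1$.

*Step 1: wave packets.* Fix a nonzero $\chi_0\in C_c^\infty$. Let $\varphi_{y,\eta}=E_1f_{y,\eta}$, where $\widehat f_{y,\eta}(\xi)=R^{3/2}\chi_0(R(\xi-\eta))e^{-iy\cdot\xi}$. Only $\eta\in3B_1$ occur, and for every $n$,
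$$|\varphi_{y,\eta}(t,x)|\lesssim R^{-3/2}\langle t/\rho\rangle^n\big\langle(x-y-t\nabla\Phi_1(\eta))/R\big\rangle^{-n}.$$
The $f_{y,\eta}$ form a continuous tight frame, so
$$|J|\lesssim\iint\Big|\int av\bar\varphi_{y,\eta}\Big|\,\Big|\int a'v'\bar\varphi_{y,\eta}\Big|\,dy\,d\eta .$$

Partition space-time into cubes $q$ of side $R$, with centres $z_q=(t_q,x_q)$. Let $\gamma_q\ge1_q$ be a Schwartz bump adapted to $q$, with Fourier support in a ball of radius $1/R$ about zero. Put $b_q=a1_q/\gamma_q$. In the integral $\int b_q\,\gamma_qv\bar\varphi_{y,\eta}$, only the frequencies of $b_q$ in
$$\Gamma_\eta=\{(\tau,\xi):\eta-\xi\in3B_2,\ |\tau+\Phi_1(\eta)-\Phi_2(\eta-\xi)|\lesssim1/R\}$$
contribute. Define
$$\mathcal A_q(\eta)=\int_{\Gamma_\eta}|\widehat{b_q}|^2,\qquad m_q=\int|v(z)|^2\langle(z-z_q)/R\rangle^{-10}dz .$$
By Plancherel's theorem and Cauchy–Schwarz,
$$\Big|\int_qav\bar\varphi_{y,\eta}\Big|\lesssim R^{-3/2}\big\langle(x_q-y-t_q\nabla\Phi_1(\eta))/R\big\rangle^{-10}\big(\mathcal A_q(\eta)\,m_q\big)^{1/2}.$$
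Use primes for the corresponding objects built from $a',v'$. Integrating in $y$, we obtain
$$|J|\lesssim\sum_{q,q'}\int\big(\mathcal A_qm'_{q'}\big)^{1/2}\big(\mathcal A'_{q'}m_q\big)^{1/2}w_{q,q'}\,d\eta,$$
where the sum is over cubes meeting the respective supports, and
$$w_{q,q'}=\big\langle(x_{q'}-x_q-(t_{q'}-t_q)\nabla\Phi_1(\eta))/R\big\rangle^{-10}.$$
Now apply Cauchy–Schwarz, and note that $\sum_q\|b_q\|_{L^2}^2\le\|a\|_{L^2}^2$. By symmetry, it suffices to show, for fixed $q$ and $(\tau,\xi)$, that
$$\sum_{q'}m'_{q'}\int_\Sigma w_{q,q'}\,d\eta\lesssim R^{-2},\qquad\Sigma=\{\eta\in3B_1:(\tau,\xi)\in\Gamma_\eta\}.\tag{6.1}$$

*Step 2: the flux bound.* For $h\ge1$, let
$$S_h=\{(t,x):|t|\sim\rho,\ |x-t\nabla\Phi_1(\eta)|\le hR\text{ for some }\eta\in\Sigma\}.$$
We claim that, uniformly in $z_0$,
$$\int_{z_0+S_h}|v'|^2\lesssim hR .\tag{6.2}$$
Let $V_j$ be $\nabla\Phi_j$ at the centre of $B_j$. Put $n=V_1-V_2$, and let $\mathcal H$ be the Hessian of $\Phi_1$ at the centre of $B_1$. The kernel of $E_2E_2^*$ decays rapidly outside a cone
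$$|x-x'-(t-t')V_2|\le C\delta|t-t'| .$$
Suppose that $(t,x),(t',x')\in S_h$ satisfy this inequality, and let $\eta,\eta'$ be associated points of $\Sigma$. Then
$$t'\big(\nabla\Phi_1(\eta)-\nabla\Phi_1(\eta')\big)=-(t-t')(n+O(\delta))+O(hR).$$
Hence
$$t'(\eta-\eta')=-(t-t')(\mathcal H^{-1}n+O(\delta))+O(hR).$$
On the other hand, the definition of $\Sigma$ and the mean value theorem give
$$|(n+O(\delta))\cdot t'(\eta-\eta')|\lesssim\rho/R=R .$$
Since $n\cdot\mathcal H^{-1}n\gtrsim1$ and $\delta$ is small, we conclude that $|t-t'|\lesssim hR$.

The part of $E_2E_2^*$ with $|t-t'|\lesssim hR$ has norm $O(hR)$ on $L^2L^2$. The remaining part, restricted to $z_0+S_h$, is dominated by an integrable convolution kernel. This proves (6.2).

*Step 3.* Decompose $w_{q,q'}$ into the regions where it is comparable to $h^{-10}$, for dyadic $h\ge1$. For fixed $q'$, such a region has measure $O((h/R)^3)$ in $\eta$, because $|t_q-t_{q'}|\sim\rho$ and $\nabla\Phi_1$ is bi-Lipschitz. It meets $\Sigma$ only if $q'\subset z_q+S_{Ch}$. Averaging (6.2) in $z_0$ shows that the sum of $m'_{q'}$ over these cubes is $O(hR)$. So the left side of (6.1) is $\lesssim\sum_hh^{-10}(h/R)^3hR\lesssim R^{-2}$. ∎

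### 6.2. Sums of blocks

Let $I$ be a dyadic interval of length $r\in2^{\mathbb Z}$. A *block* on $I$ is a function $a$ supported in $I\times\mathbb R^3$ with
$$\|a\|_{L^2L^\infty}\le r^{-1/2},\qquad\|a\|_{L^2}\le r^{1/2}.$$
In particular, $\|T_a\|\le\|a\|_{L^1L^\infty}\le1$.

**Lemma 6.3.** *If $a$ is a sum of $n$ blocks on distinct intervals, then $\|T_a\|\lesssim\log^2(2n)$.*

*Proof.* Suppose first that all intervals have the same length $r$. Splitting by parity, we may assume that their mutual distances are at least $r$. Choose $t_0$, at distance at least $r/2$ from all of them, which divides the blocks into two groups of at most $\lceil n/2\rceil$. Let $T_\pm$ be the corresponding operators.

The operator $T_-^*T_-+T_+^*T_+$ has the same norm as the block matrix $(T_iT_j^*)_{i,j=\pm}$. Therefore
$$\|T_-+T_+\|^2\le\max_\pm\|T_\pm\|^2+\|T_-T_+^*\|+2\|T_-^*T_+\| .$$
The part of $a$ with $|t-t_0|\sim2^jr$ has squared $L^2$ norm $\lesssim r\min(2^j,n)$. By Lemma 6.2, the last two terms are
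$$\lesssim\sum_{j,k\ge0}2^{-\max(j,k)}\min(2^j,n)^{1/2}\min(2^k,n)^{1/2}\lesssim\log(2n).$$
By induction, $\|T_a\|\lesssim\log(2n)$ in this case.

Next, let $a,a'$ be single blocks on intervals $I,I'$ of lengths $r\le r'$, and put $\rho=r^{1/3}(r')^{2/3}$. The part of $a'$ within distance $\rho$ of $I$ has $L^1L^\infty$ norm $\lesssim(\rho/r')^{1/2}$. Decompose the rest dyadically by the distance to $I$, and apply Lemma 6.2. We obtain
$$\|T_a^*T_{a'}\|+\|T_aT_{a'}^*\|\lesssim(\rho/r')^{1/2}+(rr')^{1/2}/\rho\lesssim(r/r')^{1/6}.$$

In general, write $T_a=\sum_rT^{(r)}$ according to the lengths of the intervals. For $r\le r'$, the norms of $T^{(r)*}T^{(r')}$ and $T^{(r)}T^{(r')*}$ are
$$\lesssim\min\big(\log^2(2n),\ n^2(r/r')^{1/6}\big).$$
The Cotlar–Stein lemma completes the proof. ∎

### 6.3. Proof of Theorem 6.1

Let $a$ be a sum of $n$ nonnegative blocks on distinct intervals. Multiplication by a unimodular function preserves blocks, so Lemma 6.3 gives
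$$\int a\,|E_1f|\,|E_2g|\lesssim\log^2(2n)\|f\|_{L^2}\|g\|_{L^2}.$$
We now use vector-valued transference, as in [1]. Let $u_j$ be a step wave with $n_j$ steps of the form $E_jf_J$, where $\|f_J\|_{L^2}\le1$. Then $|u_j|\le(\sum_J|E_jf_J|^2)^{1/2}$, and Khintchine's inequality gives
$$\int a|u_1u_2|\lesssim\log^2(2n)\,(n_1n_2)^{1/2}.$$
This integral is also at most $\|a\|_{L^1L^\infty}\le n$. A geometric mean of the two bounds is $\lesssim n^{3/10}(n_1n_2)^{3/8}$. Since $3/8<1/2$, (F4) yields
$$\int a|u_1u_2|\lesssim n^{3/10}\|u_1\|_{V^2}\|u_2\|_{V^2}\tag{6.3}$$
for all $u_1,u_2$ as in the theorem.

Finally, let $a\ge0$ with $\|a\|_{L^3}=1$. For $r\in2^{\mathbb Z}$, let $h_r(t)$ be the decreasing rearrangement of $a(t,\cdot)$ evaluated at $r^2$. Put
$$a_r=a\,1_{\{h_{2r}<a\le h_r\}}.$$
Then $a=\sum_ra_r$, and $a_r(t,\cdot)$ is supported in a set of measure at most $4r^2$.

For a dyadic interval $I$ of length $r$, let $\alpha_I^3=r^2\int_Ih_r^3\,dt$. Then $\sum_I\alpha_I^3\lesssim1$. By Hölder's inequality, $\int_Ih_r^2\,dt\le\alpha_I^2/r$. So $1_Ia_r$ is $2\alpha_I$ times a block on $I$.

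There are $O(8^k)$ intervals with $\alpha_I\sim2^{-k}$. By (6.3),
$$\int a|u_1u_2|\lesssim\sum_{k\ge-C}2^{-k}8^{3k/10}\|u_1\|_{V^2}\|u_2\|_{V^2}\lesssim\|u_1\|_{V^2}\|u_2\|_{V^2}.$$
The theorem follows by duality. ∎
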